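# A stable Oka principle for all quasi-projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complex manifold $Y$ has the Oka-Grauert property if the inclusion $\mathcal O(S,Y)\hookrightarrow\mathcal C(S,Y)$ is a weak equivalence for every Stein manifold $S$. Most algebraic manifolds do not. We prove that all quasi-projective manifolds, including the hyperbolic ones, acquire the property when maps are allowed to be multivalued and constant branches may be added. The stabilized space of holomorphic finite correspondences from $S$ to $Y$ with complete intersection fibres is weakly equivalent to the space of continuous maps from $S$ to $\Omega_0^\infty(MU\wedge Y_+)$. We also obtain an Oka principle with approximation for an arbitrary quasi-projective target, with a number of branches independent of the source. For projective $Y$, we determine which cohomology classes of $S\times Y$ come from analytic cycles that are finite over $S$.

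## 1. Introduction

This paper extends Gromov's Oka principle, in a stable form, to every quasi-projective target, and computes the homotopy types that result.

Gromov [13] proved that a manifold with a dominating spray has the Oka-Grauert property. Forstnerič extended this to *Oka manifolds*, those satisfying Runge approximation on convex sets [12]. Lárusson [16] showed that the Oka-Grauert property is an excision property of a simplicial sheaf on the Stein site, and so placed it alongside the homotopy theory of schemes. The class of known Oka manifolds has recently grown a great deal: An, Du, Guo, Wang, and Xie [2] proved that it contains all strongly dominable manifolds and all rationally connected projective manifolds.

The class is nevertheless small. A projective manifold with the Oka-Grauert property is special in the sense of Campana [7], so in positive dimension it is never of general type. Even special manifolds can lack the property [23]. Passing to a fixed symmetric power does not give an Oka target either, since the symmetric powers of a manifold of general type and dimension at least two are again of general type [4].

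In topology and in the homotopy theory of schemes, one stabilizes by passing from points to finite configurations of points and letting their number grow. Our main result, Theorem 2.1, says that this removes every analytic obstruction. We use finite subschemes that are local complete intersections, because their moduli spaces are manifolds. Although these manifolds need not be Oka, their union has the Oka-Grauert property. For $Y$ projective of dimension $n$ and $k\geq1$, the $k$-th homotopy group of the stabilized space of holomorphic correspondences from $S$ to $Y$ is the complex cobordism group $MU^{2n-k}(S\times Y)$.

The central step is Theorem 3.1: adding sufficiently many constant points factors, up to homotopy, through an Oka manifold. We put the moving point and a fixed point on a curve that varies in a vector space, and let them move inside a divisor of high degree on that curve. The exponential maps of the generalized Jacobians of the curves then supply enough entire maps. The use of relative curves and their Picard groups is borrowed from the work of Suslin and Voevodsky on finite correspondences. To pass from entire maps to the Oka property we rely on a theorem from the preprint [2], stated below as Theorem 3.2.

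The closest earlier results are in [3], where families of connected complex Lie groups over Oka bases, and certain relative Hilbert schemes of nodal curves, are shown to be Oka. Proposition 3.4 is of the same kind. Forstnerič's Oka principle for multivalued sections [11] is a different statement, as it assumes sprays on the target. To our knowledge, no Oka principle for arbitrary quasi-projective targets, with the source and its complex structure fixed, was known before.

Section 4 is purely topological. It identifies the limiting homotopy type by Segal's scanning method [21], carried out with simplicial sheaves. The appearance of cobordism there is to be expected from Kazarian's theory of multisingularities [15] and from the motivic theorems of [6, 10]. Section 5 draws consequences that can be stated without Hilbert schemes. We do not treat sections of nontrivial families, or compact Kähler targets that are not algebraic.

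Throughout, $Y$ is a connected quasi-projective complex manifold with a base point $y_0$. Stein manifolds have finite dimension, mapping spaces carry the compact-open topology, and $s$ is the singular functor. We abbreviate "local complete intersection" to *lci*.

## 2. Every quasi-projective manifold has the stable Oka-Grauert property

For $N\geq1$, let $H_{d,N}$ be the space of pairs $(Z,g)$, where $Z\subset\mathbb C^N$ is an lci subscheme of dimension zero and length $d$, and $g:Z\to Y$ is a morphism. We call $g$ the *label*. Taking graphs identifies $H_{d,N}$ with a Zariski open subset of the Hilbert scheme of $\mathbb C^N\times Y$, so it is quasi-projective.

The local equations of a finite lci subscheme may be perturbed freely. Hence $H_{d,N}$ is smooth and the reduced subschemes are dense in it, so it is connected. For the same reason, the universal family
$$\mathcal Z\subset H_{d,N}\times\mathbb C^N$$
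is a submanifold of codimension $N$.

A holomorphic map $S\to H_{d,N}$ amounts to a closed subspace $Z\subset S\times\mathbb C^N$, finite and flat of degree $d$ over $S$ with lci fibres, together with a holomorphic map $Z\to Y$. We call this a *holomorphic correspondence* from $S$ to $Y$. When $S$ is Stein, the embedding is no restriction: the direct image of $\mathcal O_Z$ is a vector bundle on $S$, so it has finitely many global generators.

Put $H_d=H_{d,2d}$. Adding the last basis vector of $\mathbb C^{2d+2}$, labelled by $y_0$, embeds $H_d$ in $H_{d+1}$ as a closed submanifold. Let $H_\infty=\bigcup H_d$, with the colimit topology, and let
$$\operatorname{Cor}(S,Y)=\operatorname*{colim}_d\, s\mathcal O(S,H_d).$$
Finally, let $MU$ be the complex cobordism spectrum, and write $\Omega_0^\infty$ for the base component of the infinite loop space of a spectrum.

**2.1. Theorem.** *For every connected quasi-projective manifold $Y$ and every Stein manifold $S$, the inclusion*
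$$\operatorname{Cor}(S,Y)\hookrightarrow s\mathcal C(S,H_\infty)$$
*is a weak equivalence. The Pontryagin-Thom construction gives a weak equivalence*
$$\operatorname{Cor}(S,Y)\to s\mathcal C\big(S,\Omega_0^\infty(MU\wedge Y_+)\big).$$

*Proof.* By Theorem 4.1 below, the Pontryagin-Thom map $H_\infty\to\Omega_0^\infty(MU\wedge Y_+)$ is a weak equivalence. So the second assertion follows from the first.

Let $k\geq0$, and consider a map of pairs
$$f:(D^k,\partial D^k)\to\big(\mathcal C(S,H_\infty),\mathcal O(S,H_d)\big).$$
We must deform $f$ into $\mathcal O(S,H_e)$ for some $e\geq d$, keeping the boundary in $\mathcal O(S,H_e)$.

We first bound the degree. The homotopy groups $MU_i(Y)$, $i\geq1$, of $H_\infty$ are finitely generated. Being equivalent to a connected infinite loop space, $H_\infty$ therefore has a CW model with finite skeleta [18, §4.5]. The variety $H_d$ has the homotopy type of a finite complex. Hence, for every $m$, we can attach finitely many cells to $H_d$ to get a space $K$ with an $m$-connected map $K\to H_\infty$ extending the inclusion.

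By compactness of the cells, the image of $K$ lies in some $H_{d'}$. If $m\geq k+\dim_{\mathbb R}S$, the map $D^k\times S\to H_\infty$ factors through $K$ up to homotopy relative to $\partial D^k\times S$. After increasing $d$, we may thus assume that $f$ takes values in $\mathcal C(S,H_d)$.

Theorem 3.1 provides a square of holomorphic maps
$$
\begin{array}{ccc}
X&\xrightarrow{\ j\ }&M\\
{\scriptstyle p}\downarrow\ \ &&\ \ \downarrow{\scriptstyle\mu}\\
H_d&\hookrightarrow&H_e
\end{array}
$$
that commutes up to a homotopy through holomorphic maps. Here $M$ is Oka and $p$ is a composition of two affine bundles.

Since affine bundles have contractible fibres, $f|\partial D^k$ has a continuous lifting by $p$. By the parametric Oka principle for liftings in bundles with Oka fibres [12, §7.4], we may take the lifting to be a family of holomorphic maps. It extends to a continuous lifting $\tilde f$ of $f$, again because the fibres are contractible.

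Since $M$ is Oka, $\mathcal O(S,M)\hookrightarrow\mathcal C(S,M)$ is a weak equivalence [12, Ch. 5]. So $j\tilde f$ deforms, relative to $\partial D^k$, into $\mathcal O(S,M)$, and $\mu j\tilde f$ deforms in the same way into $\mathcal O(S,H_e)$. The homotopy in the square joins $f$ to $\mu j\tilde f$ and keeps the boundary maps holomorphic. ∎

In particular, the weak homotopy type of $\operatorname{Cor}(S,Y)$ depends only on the homotopy types of $S$ and $Y$. Together with [16, Thm. 3.4], the theorem also shows that $\operatorname{Cor}(\cdot,Y)$ satisfies finite excision on the Stein site. The unstabilized sheaf $s\mathcal O(\cdot,Y)$ does so only when $Y$ has the Oka-Grauert property [16, Thm. 2.1].

## 3. Adding points factors through an Oka manifold

This section proves the factorization used above.

**3.1. Theorem.** *For every $d\geq1$, there are an integer $e>d$, a composition $p:X\to H_d$ of two holomorphic affine bundles, an Oka manifold $M$, and holomorphic maps $j:X\to M$ and $\mu:M\to H_e$, such that $\mu j$ is homotopic through holomorphic maps to the composition of $p$ with the inclusion $H_d\hookrightarrow H_e$.*

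Recall that $M$ is *dominable* at a point $a$ if some holomorphic map from a Euclidean space to $M$ is a submersion at a preimage of $a$. We need the following result [2, Thm. 1.8 and Prop. 2.2].

**3.2. Theorem (An, Du, Guo, Wang, Xie).** *A complex manifold of dimension $m\geq1$ that is dominable at every point outside a set of $(2m-1)$-dimensional Hausdorff measure zero is Oka.*

We begin by simplifying the target. Let $V$ be any connected quasi-projective manifold. By Jouanolou's lemma [14], there is an affine bundle $V'\to V$ whose total space is an affine variety. Embed $V'$ with positive codimension in an affine space, and let $X$ be the total space of its normal bundle. Then $X$ is a connected smooth affine variety of dimension $n\geq1$ with algebraically trivial tangent bundle, and $p:X\to V$ is a composition of two affine bundles.

Fix a point $x_0\in X$ and a closed algebraic embedding $X\subset\mathbb C^l$.

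**3.3. Lemma.** *There are a finite-dimensional vector space $B$ and a smooth connected closed subvariety $C\subset B\times X\times\mathbb C$, with fibres $C_b\subset X\times\mathbb C$ over $B$, such that:*

1. *The projection $\pi:C\to B\times\mathbb C$ is finite and flat, and is étale over $B\times\{0\}$.*
2. *Every $C_b$ contains $(x_0,0)$.*
3. *There is a morphism $\beta:X\to B$ such that $(x,1)$ is a smooth point of $C_{\beta(x)}$ for all $x\in X$.*
4. *Every $C_b$ is reduced, and $C_b$ is smooth and connected for all $b$ in a dense Zariski open set $B^\circ$.*

*Proof.* Let $B$ be the space of restrictions to $X$ of affine maps $\mathbb C^l\to\mathbb C^n$. A general linear map $u:\mathbb C^l\to\mathbb C^n$ satisfies $|x|\leq\text{const}\cdot(1+|u(x)|)$ on $X$. Put
$$P=(u_1^2,\dots,u_n^2)+b_0,$$
where $b_0\in B$ is general subject to $P(x_0)=0$. Affine functions separate points and tangent vectors of $X$, so by Sard's theorem all zeros of $P$ on $X$ are simple. Define
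$$C=\{(b,x,t):P(x)+t\,b(x)=0\}.$$

The defining map is submersive in $b$ where $t\neq0$, and in $x$ at the points of $C$ where $t=0$. Thus $C$ is smooth of dimension $\dim B+1$, and $\pi$ is étale over $t=0$. The dense part $t\neq0$ of $C$ is an affine bundle over $X\times\mathbb C^\times$, so $C$ is connected.

Since $P$ grows quadratically on $X$, the affine morphism $\pi$ is proper and hence finite. A finite morphism between manifolds of the same dimension is flat. This proves (1), and (2) is clear.

Taking 1-jets gives a surjection from the trivial bundle $X\times B$ onto $\mathbb C^n\oplus\operatorname{Hom}(TX,\mathbb C^n)$. It splits because $X$ is affine. We can therefore choose $\beta$ so that $P+\beta(x)$ vanishes at $x$, with derivative there given by a fixed trivialization of $TX$. This proves (3).

Each $C_b$ is finite, flat, and generically étale over $\mathbb C$, so it is reduced. The generic fibre of $C\to B$ is smooth and irreducible, and has a rational point by (2). Hence it is geometrically connected, which gives (4). ∎

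For $\delta\geq1$, let $M_\delta$ be the space of pairs $(b,D)$, where $D$ is an effective Cartier divisor of degree $\delta$ on $C_b$. It is an open subscheme of the relative Hilbert scheme of $C$ over $B$.

The map $M_\delta\to B$ is smooth. Indeed, a divisor is given by one equation near each of finitely many points, and lifting these equations lifts the divisor over any infinitesimal extension of the base. The fibres over $B^\circ$ are symmetric powers of connected smooth curves. It follows that $M_\delta$ is a connected manifold, in which the preimage $M_\delta^\circ$ of $B^\circ$ is Zariski open and dense.

**3.4. Proposition.** *There is $\delta\geq1$ such that $M_\delta$ is Oka.*

The functions used in the proof are of the type of the Baker-Akhiezer functions in the theory of integrable systems.

*Proof.* We shall construct a holomorphic map from a Euclidean space to $M_\delta$ whose image contains $M_\delta^\circ$. The critical values of a holomorphic map lie in a countable union of complex submanifolds of positive codimension, so Theorem 3.2 will then apply.

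*Compactifying the curves.* Let $r$ be the degree of $\pi$. The coordinate ring of $C$ is a projective module over the polynomial ring $\mathbb C[B][t]$, and the trace splits off the summand generated by $1$. By the Quillen-Suslin theorem, it has a basis $e_1=1,e_2,\dots,e_r$.

Choose $c\geq1$ at least as large as the degree in $t$ of every structure constant of this basis. Then the span of
$$1,\ t^{-c}e_2,\ \dots,\ t^{-c}e_r$$
over $\mathbb C[B][t^{-1}]$ is closed under multiplication. It defines a finite flat extension $\pi:\overline C\to B\times\mathbb P^1$ with
$$\pi_*\mathcal O_{\overline C}=\mathcal O\oplus\mathcal O(-c)^{r-1}.$$
As in the lemma, every curve $\overline C_b$ is reduced. Each of its irreducible components maps onto $\mathbb P^1$.

*A family of line bundles.* Let $\Xi$ be the complex vector space with basis $t^{-k}e_i$, where $1\leq k\leq c$ and $2\leq i\leq r$. For $\xi\in\Xi$, define a line bundle $L_{b,\xi}$ on $\overline C_b$ by gluing the trivial bundles on $\{t\neq\infty\}$ and $\{t\neq0\}$ with $e^{-\xi}$. These bundles form a holomorphic family over $B\times\Xi$. A section of $L_{b,\xi}(m)=L_{b,\xi}\otimes\pi^*\mathcal O(m)$ is a holomorphic function $\phi$ on $C_b$ such that
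$$\phi_\infty=t^{-m}e^{-\xi}\phi$$
is holomorphic at infinity.

Write $\pi_*L_{b,\xi}=\bigoplus_{i=1}^r\mathcal O(a_i)$. The degree is constant in the family, so $\sum a_i=-c(r-1)$. Since $L_{b,\xi}$ is topologically trivial, $L_{b,\xi}(-1)$ has negative degree on every component of the reduced curve $\overline C_b$, and thus has no nonzero sections. Hence all $a_i\leq0$, and therefore all $a_i\geq-c(r-1)$. With $m=cr$, we get
$$H^1\big(\overline C_b,L_{b,\xi}(m-1)\big)=0\qquad\text{for all }(b,\xi)\in B\times\Xi.\tag{$*$}$$
Put $\delta=mr$.

*The entire map.* Let $E$ be the set of triples $(b,\xi,\phi)$, where $\phi$ is a section of $L_{b,\xi}(m)$ with $\phi_\infty=1$ on the scheme $\{t^{-1}=0\}$.

By $(*)$ and Grauert's base change theorem, the sections of $L_{b,\xi}(m)$ form a vector bundle over $B\times\Xi$, and restriction to $\{t^{-1}=0\}$ is a surjection of vector bundles. Thus $E$ is a holomorphic affine bundle over $B\times\Xi$. By Cartan's Theorem B and Grauert's Oka principle, it is trivial. So $E$ is biholomorphic to a Euclidean space.

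For $(b,\xi,\phi)\in E$, the section $\phi$ has no zeros at infinity, so it vanishes identically on no component. Its zero scheme is a Cartier divisor of degree $\delta$ contained in $C_b$. These divisors form a flat family over $E$, and so define a holomorphic map $E\to M_\delta$.

*Its image.* Let $(b,D)\in M_\delta^\circ$. Then $C_b$ is a connected open Riemann surface, so $D$ is the divisor of a holomorphic function $\phi_0$. For large $\rho$, the set $U=\{|t|>\rho\}\subset C_b$ is a disjoint union of punctured discs missing $D$.

As $\deg D=mr$, the winding numbers of $t^{-m}\phi_0$ on these discs add up to zero. Every system of winding numbers with sum zero is realized by a class in $H^1(C_b,\mathbb Z)$, and hence by a holomorphic function without zeros. After dividing $\phi_0$ by such a function, we have
$$t^{-m}\phi_0=e^h\quad\text{on }U,$$
with $h$ holomorphic.

Write $h=\sum h_i(t)e_i$ and expand each $h_i$ in a Laurent series on $|t|>\rho$. Split the result as
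$$h=h_++\xi+h_-,$$
where $h_+$ collects the nonnegative powers of $t$ and $\xi$ collects the terms in $\Xi$. Then $h_+$ is holomorphic on all of $C_b$. The remainder $h_-$ involves only $t^{-k}$ with $k\geq1$, and $t^{-k}e_i$ with $k>c$ and $i\geq2$. So it is $t^{-1}$ times a function holomorphic near infinity on $\overline C_b$.

The function $\phi=e^{-h_+}\phi_0$ has divisor $D$, and $\phi_\infty=e^{h_-}$. Thus $(b,\xi,\phi)$ lies in $E$ and maps to $(b,D)$. ∎

Fix such a $\delta$ and write $M=M_\delta$. By (1) and (2) of Lemma 3.3, the divisors
$$J_b=(\delta-1)\cdot(x_0,0)\subset C_b$$
form a flat family over $B$. By (3), we have a holomorphic map
$$j:X\to M,\qquad j(x)=\big(\beta(x),\ (x,1)+J_{\beta(x)}\big).\tag{$**$}$$

*Proof of Theorem 3.1.* Apply the construction to $V=H_d$. For a finite lci subscheme $D\subset X\times\mathbb C$, pull back the universal family by $D\to X\to H_d$. This gives
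$$Z(D)=\mathcal Z\times_{H_d}D,$$
with its map to $Y$. We embed $Z(D)$ in $\mathbb C^N=\mathbb C^{2d}\times\mathbb C^l\times\mathbb C$ by the coordinates $(w,x,t-1)$.

The scheme $Z(D)$ is finite and flat with lci fibres over the lci scheme $D$, so it is lci. It varies in a flat family when $D$ does. Choose $e>d\delta$ with $2e>N$, and fix $e-d\delta$ distinct points in $\mathbb C^{2e}\setminus\mathbb C^N$, labelled by $y_0$. Let $\mu(b,D)\in H_e$ be the union of $Z(D)$ and these points.

For $\lambda\in[0,1]$, let $f_\lambda(x)$ be the union of the same fixed points with
$$p(x)\times\{(\lambda x,0)\}\qquad\text{and}\qquad Z\big(J_{\lambda\beta(x)}\big).$$
The last coordinate of $\mathbb C^N$ is $0$ on the support of the first scheme and $-1$ on the support of the second, so they are disjoint. Hence $f_\lambda:X\to H_e$ is a homotopy of holomorphic maps, and $f_1=\mu j$.

Now $f_0(x)$ is the union of $p(x)\subset\mathbb C^{2d}$ with a labelled scheme that is independent of $x$ and supported off $\mathbb C^{2d}$. The labelled schemes supported off $\mathbb C^{2d}$ form a nonempty Zariski open subset of $H_{e-d,2e}$, and this subset is connected. Moving along a path in it, we deform $f_0$ through holomorphic maps to the composition of $p$ with $H_d\hookrightarrow H_e$. ∎

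## 4. Scanning and complex cobordism

The universal family $\mathcal Z\subset H_{d,N}\times\mathbb C^N$ is proper over $H_{d,N}$, has a complex normal bundle of rank $N$, and maps to $Y$. The Pontryagin-Thom construction therefore gives a map
$$\tau:H_{d,N}\to\Omega^{2N}\big(MU(N)\wedge Y_+\big).$$
Up to homotopy, these maps are compatible with increasing $N$ and take disjoint unions to sums. After subtracting $d$ times the class of $y_0$, they yield a map from $H_\infty$ to the base component of the infinite loop space.

**4.1. Theorem.** *The map $\tau:H_\infty\to\Omega_0^\infty(MU\wedge Y_+)$ is a weak equivalence.*

We work with sheaves on the site of smooth manifolds. The realization $|F|$ of a sheaf or simplicial sheaf $F$ is obtained by evaluating it on the extended simplices [17, §2.4]. Realization preserves finite products and recovers the homotopy type of a manifold from the sheaf it represents. Call a map an *equivalence* if its realization is a weak equivalence. We use two standard criteria.

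**(A)** A stalkwise weak equivalence of simplicial presheaves is an equivalence. This follows from descent for topological hypercovers [9]; see also [1].

**(B)** A map of sheaves $F\to G$ is an equivalence if it has the following property [17, Prop. 2.18]. Given a section of $G$ over a manifold $T$ and a lifting near a closed set $A\subset T$, the section is concordant relative to $A$ to one with a global lifting that agrees with the given lifting near $A$.

*Proof of Theorem 4.1.* Fix $N\geq2$, and let $H=\coprod_{d\geq0}H_{d,N}$.

*Step 1: Germs of subschemes.* Let $a_1,\dots,a_{2N}$ be the real coordinates on $\mathbb C^N$, and let $\Lambda_k=\{a_1=\dots=a_k=0\}$. Consider smooth maps $T\to H$, and identify two of them if the corresponding families agree near $T\times\Lambda_k$. Let $\Psi_k$ be the associated sheaf. Then $|\Psi_0|\simeq H$.

Near a disjoint union of two subschemes, $H$ is the product of neighbourhoods of the two. Consequently, a germ of $\Psi_k$ at $t\in T$ has a unique representing germ $z:(T,t)\to H$ with $z(t)$ supported in $\Lambda_k$.

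A section of $\Psi_k$ has a *support* in $T\times\Lambda_k$, which is closed and proper over $T$. Sections with disjoint supports can be added. For $k\geq1$, the space $|\Psi_k|$ is connected, since any subscheme can be translated off $\Lambda_k$.

*Step 2: Delooping.* Fix $k<2N$. For sections of $\Psi_k$, write $z<z'$ if, over each point of $T$, every value of $a_{k+1}$ on the support of $z$ is less than every value on the support of $z'$. Let
$$\Gamma_q=\{(z_1,\dots,z_q)\in\Psi_k^q:\ z_i<z_{i'}\text{ for all }i<i'\}.$$
This is a simplicial sheaf. Inner faces add neighbouring entries, outer faces delete an end entry, and degeneracies insert the empty scheme.

The inclusion $\Gamma_q\subset\Psi_k^q$ is an equivalence. To see this, translate the $q$ entries separately in the direction of $a_{k+1}$. Over each point of $T$, the vectors in $\mathbb R^q$ that put the entries in order form a nonempty convex set, and the condition is open. A partition of unity gives a smooth choice of such vectors, equal to zero near any closed set over which the entries are already in order. Scaling this choice gives the concordance required in (B).

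The edgewise subdivision of $\Gamma$ has the same realization as $\Gamma$ [21, App. 1]. Its $q$-simplices are the elements
$$(l_q,\dots,l_1,z,r_1,\dots,r_q)\in\Gamma_{2q+1}.$$
Let $\Gamma'$ be the simplicial subsheaf in which the $l_i$ are supported in $a_{k+1}<0$ and the $r_i$ in $a_{k+1}>0$. The same translation argument shows that $\Gamma'_q\subset\Psi_k^{2q+1}$ is an equivalence. Hence $|\Gamma'|\simeq|\Gamma|$.

Taking the germ of $z$ along $\Lambda_{k+1}$ defines an augmentation $\Gamma'\to\Psi_{k+1}$. The stalk of $\Gamma'$ at $t$ is the nerve of a partially ordered set, with relations $z\leq l+z+r$. Each fibre of the augmentation has a least element, namely the representative supported in $\Lambda_{k+1}$ at $t$. So the augmentation is a stalkwise weak equivalence, and by (A),
$$|\Gamma|\simeq|\Psi_{k+1}|.$$

The resulting map
$$|\Psi_k|=|\Gamma_1|\to\Omega|\Psi_{k+1}|$$
is *scanning*: it translates a subscheme across the hyperplane $a_{k+1}=0$. Indeed, the 1-simplex $z$ subdivides into the edges $(z,\varnothing,\varnothing)$ and $(\varnothing,\varnothing,z)$. Move the first far to the left and the second far to the right, joining them by the translates of the vertex $z$. This gives a loop in $|\Gamma'|$ that maps to the scanning loop.

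For $k\geq1$, scanning is a weak equivalence by [22, Prop. 1.5], because $|\Psi_k|$ is connected. For $k=0$, the simplicial sheaf $\Gamma$ makes $H$ equivalent to a topological monoid with classifying space $|\Psi_1|$. Thus iterated scanning
$$H\to\Omega^{2N}|\Psi_{2N}|$$
is a group completion.

*Step 3: The last sheaf is a Thom space.* Define a sheaf $\Phi$ as follows. A section over $T$ is a closed set $\Sigma\subset T$ and a germ along $\Sigma$ of smooth data $(V,F,y)$, where:

- $V$ is a complex subbundle of rank $N$ of the trivial bundle with fibre $\mathbb C^\infty$, and $y$ is a map to $Y$;
- $F_t:\mathbb C^N\to V_t$ is a polynomial map of locally bounded degree;
- $F_t(0)=0$ exactly when $t\in\Sigma$, and the origin is then an isolated zero.

Define $\Theta$ in the same way, with $F$ replaced by a section $v$ of $V$ whose zero set is $\Sigma$. If $\gamma$ is the universal bundle of rank $N$, then $\Theta$ is the quotient of the sheaf of maps to $\gamma\times Y$ by the subsheaf of maps avoiding the zero section. By (A),
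$$|\Theta|\simeq MU(N)\wedge Y_+.$$

There are maps
$$\Theta\leftarrow\Phi\to\Psi_{2N}.$$
The first sets $v(t)=F_t(0)$. The second takes the zero scheme of $F_t$ near the origin, with constant label $y(t)$. We verify (B) for both.

Consider polynomial maps $\mathbb C^N\to\mathbb C^N$ of degree at most $m$ that vanish at the origin. Those for which this zero is not isolated form a closed algebraic set of codimension at least $m$. Indeed, some component $F_i$ of such a map vanishes on a positive-dimensional irreducible component, through the origin, of $\{F_1=\dots=F_{i-1}=0\}$. This imposes at least $m$ linear conditions on $F_i$, as one sees from the powers of a coordinate that is nonconstant there.

Now suppose that $(V,v,y)$ is given over $T$, and $F$ is given near $A$. Extend $F-v$ by a cutoff function. For $2m>\dim T$, small perturbations on a locally finite cover, made away from $A$, move $F-v$ off the exceptional set along $\Sigma$. This gives the required lifting to $\Phi$.

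For the second map, let $z\in\Psi_{2N}(T)$ have support $\Sigma\subset T$, and suppose a lifting is given near $A$. We first make the labels $g_t$ constant. Choose a smooth map $y$ near $\Sigma$ that approximates $t\mapsto g_t(0)$ and agrees with the given map near $A$. Choose also holomorphic charts $\kappa_y:(Y,y)\to(T_yY,0)$ depending smoothly on $y$. They are obtained by averaging local choices with derivative the identity. The labels
$$\kappa_{y(t)}^{-1}\circ\big(\lambda\,\kappa_{y(t)}\circ g_t\big),\qquad0\leq\lambda\leq1,$$
define a concordance, relative to $A$, to constant labels.

It remains to choose equations. For $t\in\Sigma$, let $I_t$ be the ideal of $z(t)$ in the local ring at the origin, and let $\mathfrak m$ be the maximal ideal. The spaces $Q_t=I_t/\mathfrak mI_t$ form a continuous vector bundle of rank $N$ over $\Sigma$, locally pulled back from the conormal bundle of $\mathcal Z$. Choose a smooth subbundle $V$ near $\Sigma$ and a continuous isomorphism $V^*|\Sigma\to Q$, extending those given near $A$.

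Locally, there are smooth families of polynomial maps $F_t:\mathbb C^N\to V_t$ that vanish on $z$ and induce approximately this isomorphism. This is because the polynomials of sufficiently high bounded degree that vanish on a subscheme form a vector bundle over $H_{d,N}$ and generate its ideal. Patch these families with a partition of unity, keeping the given one near $A$.

By Nakayama's lemma, the resulting $F_t$ generates $I_t$ for each $t\in\Sigma$. For nearby parameters, its zero scheme near the origin contains $z$ and has the same length, so the two coincide. This is the required lifting. We conclude that
$$|\Psi_{2N}|\simeq MU(N)\wedge Y_+.$$

Iterated scanning is adjoint to the section $(z,w)\mapsto z-w$ of $\Psi_{2N}$ over $H\times\mathbb C^N$, whose support is $\mathcal Z$. We may build its lifting $F$ from translates of local equations of $\mathcal Z$. Then $V|\mathcal Z$ is the normal bundle, and $v$ vanishes transversely along $\mathcal Z$. Hence the group completion of Step 2 is the map $\tau$.

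*Step 4: Passing to the limit.* The monoid $H$ is homotopy commutative, since one subscheme can be translated around another. Let $H_{\infty,N}$ be the telescope of the maps $H_{d,N}\to H_{d+1,N}$ that add a distant point labelled by $y_0$. By the group completion theorem in the form proved in [20], the map
$$H_{\infty,N}\to\Omega_0^{2N}\big(MU(N)\wedge Y_+\big)$$
is acyclic.

For $d\geq2$, the reduced locus in $H_{d,N}$ has fundamental group $\pi_1(Y)\wr\mathfrak S_d$. This group surjects onto $\pi_1(H_{d,N})$, because the complement of the reduced locus is a proper subvariety. A transposition maps to the identity, as shown by the family $\{w_1^2=\epsilon,\ w_2=\dots=w_N=0\}$ with constant label. The quotient of the wreath product by the normal closure of a transposition is abelian. So $\pi_1(H_{\infty,N})$ is abelian, and the acyclic map above is a weak equivalence.

Inside $\mathbb C^{N+1}$, adding a distant point of $\mathbb C^N$ is homotopic to adding a fixed point off $\mathbb C^N$. By cofinality, for every finite complex $K$ the free homotopy classes therefore satisfy
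$$[K,H_\infty]=\operatorname*{colim}_N\operatorname*{colim}_d\,[K,H_{d,N}]=\big[K,\Omega_0^\infty(MU\wedge Y_+)\big].$$
Both spaces are connected with abelian fundamental group. Taking $K$ to be a sphere of each dimension shows that $\tau$ is a weak equivalence. ∎

## 5. Multivalued maps and analytic cycles

Let $\operatorname{SP}^dY$ be the $d$-th symmetric power of $Y$. A holomorphic map into it is a $d$-valued holomorphic map into $Y$. The next result includes approximation, with a number of branches that does not even depend on the dimension of the source.

**5.1. Theorem.** *For every connected quasi-projective manifold $Y$ and every $y_0\in Y$, there is an integer $\delta\geq1$ with the following property. Let $S$ be a Stein manifold, $K\subset S$ a holomorphically convex compact set, and $f:S\to Y$ a continuous map that is holomorphic near $K$. Then*
$$f+(\delta-1)y_0:S\to\operatorname{SP}^\delta Y$$
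*is homotopic to holomorphic maps that approximate it uniformly on $K$ as closely as desired.*

*Proof.* Apply the construction of Section 3 to $V=Y$, with $p(x_0)=y_0$. Pushing a divisor forward as a cycle defines a holomorphic map $\nu:M\to\operatorname{SP}^\delta Y$. By $(**)$,
$$\nu j(x)=p(x)+(\delta-1)y_0.$$

Lift $f$ through the two affine bundles in turn, using Theorem B on a Stein neighbourhood of $K$ and a partition of unity elsewhere. This gives a continuous lifting $\tilde f:S\to X$ that is holomorphic near $K$. Since $M$ is Oka, $j\tilde f$ is homotopic to holomorphic maps approximating it on $K$ [12, Thm. 5.4.4]. Compose these maps with $\nu$. ∎

Cornalba and Griffiths [8] studied the representation of rational cohomology classes of a Stein manifold by analytic cycles. We obtain an integral result on the product of a Stein manifold and a projective manifold. By a *cycle finite over $S$* we mean a finite integral combination of irreducible subvarieties of $S\times Y$, each finite and surjective over $S$.

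**5.2. Theorem.** *Let $S$ be a connected Stein manifold and $Y$ a connected projective manifold of dimension $n$. A class in $H^{2n}(S\times Y,\mathbb Z)$ is the class of a cycle finite over $S$ if and only if it lifts to $MU^{2n}(S\times Y)$. If $S$ has the homotopy type of a finite complex, such cycles span $H^{2n}(S\times Y,\mathbb Q)$.*

*Proof.* Necessity is the obstruction of Atiyah and Hirzebruch [5] in its cobordism form. A resolution of singularities of a subvariety is a proper holomorphic map from a manifold, and its cobordism class lifts the class of the subvariety.

Conversely, Poincaré duality on $Y$ identifies $MU^{2n}(S\times Y)$ with $[S,\Omega^\infty(MU\wedge Y_+)]$. Under this identification, $\tau$ on $H_d$ is the cobordism class of the proper map $\mathcal Z\to H_d\times Y$. By Theorem 2.1, every element of $MU^{2n}(S\times Y)$ is, up to a multiple of the class of $S\times\{y_0\}$, the pullback of this universal class by a holomorphic map $S\to H_d$.

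Let $Z\subset S\times\mathbb C^{2d}$ be the corresponding family. It is the preimage of $\mathcal Z$ and has the expected codimension. So the image of the pulled-back class in cohomology is represented by the pushforward to $S\times Y$ of the fundamental cycle of $Z$. That cycle is finite over $S$.

The last assertion holds because the map from complex cobordism to cohomology is rationally surjective for finite complexes. ∎

Thus, when $S$ has finite homotopy type, every graded linear map $H^*(Y,\mathbb Q)\to H^*(S,\mathbb Q)$ is induced by a rational combination of multivalued holomorphic maps. These cannot in general be algebraic, even when $S$ is affine. For example, let $S=(\mathbb C^\times)^2$ and let $Y$ be a surface with a nonzero holomorphic 2-form. By Mumford's argument [19], an algebraic correspondence takes that form to a holomorphic 2-form on a smooth rational compactification of $S$, and hence to zero. Theorem 5.2 provides holomorphic correspondences that take it to a form with a nonzero period.

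Finally, some hypothesis on $Y$ is needed. The spaces $H_d$ make sense for any complex manifold $Y$. If $Y$ is the punctured disc, the product of the values of a holomorphic correspondence from $\mathbb C^\times$ to $Y$ is bounded, and therefore constant. For a continuous correspondence, this product can have any winding number. So Theorem 2.1 fails for the punctured disc, although it holds for the twice punctured plane, which is also hyperbolic.
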